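\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The factor $17/20$ in Wirsing's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exponent $w_n^{\ast}(\xi)$ of approximation to a transcendental real number by algebraic numbers of degree at most $n$ is at least $(17n-3)/20$. This replaces the factor $1/\sqrt3\approx0.577$ of Badziahin and Schleischitz, and the factor $1/(2-\log2)\approx0.765$ of Po\"els, by $0.85$. The proof rests on a new estimate for the successive minima in the linear form problem, which is obtained with the help of B\'ezoutians.
\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J13, 11J82, 11H06}

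\section{Wirsing's problem: Background and main result}

Let $\xi$ be a transcendental real number. The height $H(\alpha)$ of an algebraic number $\alpha$ is the largest absolute value of a coefficient of its primitive minimal polynomial. The exponent $w_n^{\ast}(\xi)$ is the supremum of all $w$ such that infinitely many real algebraic numbers $\alpha$ of degree at most $n$ satisfy
\[
|\xi-\alpha|<H(\alpha)^{-w-1}.
\]
Wirsing~\cite{wirsing} asked in 1961 whether $w_n^{\ast}(\xi)\ge n$ for every $\xi$. This is clear for $n=1$, and Davenport and Schmidt~\cite{ds67} proved it for $n=2$.

For almost sixty years all general lower bounds had the form $n/2+O(1)$, the strongest being due to Tsishchanka~\cite{tsi}. Badziahin and Schleischitz~\cite{bs} were the first to increase the factor $1/2$. They proved $w_n^{\ast}(\xi)>n/\sqrt3$ for $n\ge4$ and $\overline{w}^{\ast}(\xi)\ge0.6408$, where
\[
\overline{w}^{\ast}(\xi)=\limsup_{n\to\infty}\frac{w_n^{\ast}(\xi)}{n},\qquad
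\underline{w}^{\ast}(\xi)=\liminf_{n\to\infty}\frac{w_n^{\ast}(\xi)}{n}.
\]
Po\"els~\cite{poels} superseded both estimates by showing $w_n^{\ast}(\xi)\ge n/(2-\log2)$. A $p$-adic version of his theorem was given by Dixit~\cite{dixit}. Our result is the following.

\begin{theorem}\label{main}
For every integer $n\ge1$ and every transcendental real number $\xi$,
\[
w_n^{\ast}(\xi)\ge\frac{17n-3}{20}.
\]
Consequently $\overline{w}^{\ast}(\xi)\ge\underline{w}^{\ast}(\xi)\ge0.85$.
\end{theorem}

This falls short of the conjectured bound $n$, and we do not settle Wirsing's question for any $n\ge3$. The table lists the bounds of \cite{tsi}, \cite{bs}, \cite{poels} and Theorem~\ref{main}. Its first two columns of bounds are taken from~\cite{bs}.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$n$ & Tsi & BS & Po\"els & Theorem~\ref{main}\\ \hline
4 & 3.45 & 2.64 & 3.06 & 3.25\\
5 & 4.14 & 3.34 & 3.82 & 4.10\\
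10 & 7.06 & 6.42 & 7.65 & 8.35\\
20 & 12.39 & 12.16 & 15.30 & 16.85\\
50 & 27.70 & 29.46 & 38.25 & 42.35\\
100 & 52.84 & 58.32 & 76.51 & 84.85\\
1000 & 502.98 & 577.92 & 765.19 & 849.85\\ \hline
\end{tabular}
\end{center}

The closest earlier work is~\cite{poels}. From it we take the plan of starting with an irreducible polynomial that nearly realizes Mahler's exponent, using all successive minima of a convex body, and combining the resulting inequalities. We work with the dual lattice and with shifts of its points, as in \cite{ds69,laurent,bs}. The dimensions of spaces spanned by such shifts were studied by Po\"els and Roy~\cite{pr}, and the link between Hankel matrices and B\'ezoutians is classical, see~\cite{hr}. The main new ingredient is Lemma~\ref{key}, which treats the case where all short dual vectors come from the shifts of a single vector. It is applied in an induction that runs over a whole family of convex bodies at once.

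\section{Mahler's exponent and successive minima}

\subsection{Known facts and the standing assumption}
Let $\PP_d$ be the space of real polynomials of degree at most $d$. For $f\in\PP_d$ let $\|f\|$ be its height and put $f_i=f^{(i)}(\xi)/i!$. We write $t_+=\max\{t,0\}$. Gelfond's lemma states that $\|fg\|\asymp\|f\|\,\|g\|$ in bounded degree~\cite[Lemma~A.3]{bugbuch}.

Mahler's exponent $w_n(\xi)$ is the supremum of all $w$ such that $|f(\xi)|<\|f\|^{-w}$ for infinitely many $f\in\ZZ[X]\cap\PP_n$. Wirsing~\cite{wirsing} showed that it suffices to consider irreducible $f$, and that
\begin{equation}\label{eq:wir}
n\le w_n(\xi)\le2w_n^{\ast}(\xi)-1.
\end{equation}

We argue by contradiction. \emph{For the rest of the paper we assume that}
\begin{equation}\label{eq:hyp}
w_n^{\ast}(\xi)+1<\nu:=\tfrac{17}{20}(n+1).
\end{equation}
Then $n\ge2$. Put
\[
\eps=\frac3{17},\qquad \omega=\frac{w_n(\xi)+1}{\nu},\qquad \sigma=\omega-1.
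\]
We have $n+1=(1+\eps)\nu$, and \eqref{eq:wir} gives $1+\eps\le\omega<2$. Moreover
\begin{equation}\label{eq:der}
|f'(\xi)|\ll|f(\xi)|\,\|f\|^{\nu}\qquad(f\in\ZZ[X]\cap\PP_n).
\end{equation}
For this it is enough that the distance $\rho$ from $\xi$ to the nearest complex root of $f$ is $\gg\|f\|^{-\nu}$. That non-real roots cause no difficulty is known~\cite{bug03}, and we recall the reason. Given a large constant $c$, there are $j\ge1$ and $\rho'\asymp\rho$ such that $j$ roots lie within $\rho'$ of $\xi$ and the others are further away than $c\rho'$. Then $f^{(j-1)}$ changes sign between $\xi-2\rho'$ and $\xi+2\rho'$, and we apply \eqref{eq:hyp} to the resulting real root.

Choose a sequence of primitive irreducible polynomials of degree at most $n$, with heights $H\to\infty$ and with absolute values $H^{-w_n(\xi)+o(1)}$ at $\xi$. Multiply each of them by a power of $X$ to obtain a polynomial $P$ of degree exactly $n+1$, and put $T=H^{\nu}$.

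To avoid repeated passage to subsequences, we fix a non-principal ultrafilter on the index set of this sequence. Polynomials, lattices and norms may depend on the index, whereas real parameters such as $h,q,r$ do not. Statements are meant to hold on a set of indices in the ultrafilter, so dimensions and degrees can be treated as constants. We put
\[
\lg A=\lim\frac{\log|A|}{\log H},
\]
with the limit taken along the ultrafilter, and we write $A\lesssim B$ if $\lg A\le\lg B$. By \eqref{eq:der},
\begin{equation}\label{eq:P}
\|P\|=H,\qquad P_0\lesssim HT^{-\omega},\qquad P_1\lesssim HT^{-\sigma}.
\end{equation}
By the definition of $w_n(\xi)$, every non-zero $f\in\ZZ[X]\cap\PP_n$ with $\lg\|f\|=b<\infty$ satisfies
\begin{equation}\label{eq:low}
f(\xi)\gtrsim H^{b}T^{-\omega b}.
\end{equation}

\subsection{A new estimate for the successive minima}
For $q\ge0$ consider the norm $\max\{\|f\|,T^q|f(\xi)|\}$ on $\ZZ[X]\cap\PP_n$. Let $h_0(q)\le\dots\le h_n(q)$ be the values of $\lg$ at its successive minima. These functions are continuous and non-decreasing, and their sum is $\nu q$ by Minkowski's second theorem. Define
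\[
\gamma(h,q)=\frac1\nu\sum_{i=0}^n\bigl(h_i(q)-h\bigr)_+,\qquad u_0(q)=q-h_0(q).
\]
From Minkowski's theorem and \eqref{eq:low} we get
\begin{equation}\label{eq:base}
\eps h_0(q)\le u_0(q)\le\sigma h_0(q),\qquad
\gamma(h,q)=q-(1+\eps)h\quad\text{for }h\le h_0(q).
\end{equation}
We call $q$ \emph{admissible} if $h_0(q)<1$. In that case $q<\omega$ and $u_0(q)\le\min\{\sigma,h_0(q)\}$.

With $u_0=u_0(q)$ we associate
\[
\eta_0=1-\tfrac53\min\{u_0,\tfrac13\},\qquad
\eta(r)=\min\{1,\eta_0+\tfrac53r\},\qquad
\chi(r)=\begin{cases}1/42,&r<\eta_0/7,\\0,&r\ge\eta_0/7.\end{cases}
\]
Let $\phi=\phi_q$ be the continuous function on $[0,u_0]$ determined by
\begin{equation}\label{eq:phi}
\phi(0)=0,\qquad \phi'=\min\Bigl\{1,\frac{2r+\phi}{\eta}\Bigr\}-\chi .
\end{equation}

\begin{theorem}\label{count}
Assume \eqref{eq:hyp}. If $q$ is admissible and $0\le r\le u_0(q)$, then
\[
\gamma(q-r,q)\le\phi_q(r)+\eps\bigl(1-h_0(q)\bigr).
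\]
\end{theorem}

Since $\gamma\ge0$ and $\phi$ is negative for small $r>0$, this will give the desired contradiction. For orientation, let $h_0=1$, $h=q-r=1+u$ and $k=-\partial\gamma/\partial h$. The generalized resultants of~\cite{poels} correspond, roughly, to the inequality $k(1-u)\ge r+\gamma$. Our argument yields a substitute for $k(1-\frac53u)\ge2r+\gamma$.

\section{Dual lattices, B\'ezoutians and the key lemma}

In this section we fix an admissible $q$ and a number $h$ with $h_0<h<q$, where $h_0=h_0(q)$. We put $r=q-h$ and $u=h-h_0$. Then
\begin{equation}\label{eq:basic}
r+u=u_0\le\min\{\sigma,h_0\},\qquad h\ge r+2u.
\end{equation}

\subsection{Lattices of linear functionals}
The \emph{exponents} of a normed lattice are the numbers $-\lg\lambda_i$, where the $\lambda_i$ are its successive minima. The number of its points of norm at most $\rho$ is $\asymp\prod_i\max\{1,\rho/\lambda_i\}$. Hence the number of points of norm at most $H^{-h+o(1)}$ has $\lg$ equal to $\sum(e-h)_+$, where $e$ runs over the exponents.

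For $d\ge n$ let $\Lambda_d$ be the lattice of linear functionals on $\PP_d$ that are integral on $\ZZ[X]\cap\PP_d$ and vanish on all multiples of $P$ in $\PP_d$. It has rank $n+1$, and its elements are determined by their restrictions to $\PP_n$. Put $x_i=x((X-\xi)^i)$ and
\[
\|x\|=\max\{T^{-q}|x_0|,\,T^{-r}|x_1|,\,|x_2|,\dots,|x_d|\}.
\]
We use the following notation.
\begin{itemize}
\item $\Psi_d=\nu^{-1}\sum(e-h)_+$, summed over the exponents of $\Lambda_d$.
\item $W_d$ is the span of those vectors realizing the minima whose exponent exceeds $h$.
\item $S_d$ is the set of all $x\in\Lambda_d\cap W_d$ with $\|x\|\le H^{-h}$.
\item $k=\nu^{-1}\dim W_n$ and $\vartheta=\nu(\Psi_n-\Psi_{n+1})$.
\end{itemize}
The set $S_d$ spans $W_d$, and $\lg\#S_d=\nu\Psi_d$. Restriction and the shift $(Xx)(f)=x(Xf)$ both map $\Lambda_{d+1}$ to $\Lambda_d$ and increase norms by at most a constant factor. So they map $W_{d+1}$ to $W_d$.

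\begin{lemma}\label{transfer}
Let $h'\ge0$, $0\le\ell\le a-h'$ and $\lambda\lesssim T^{-h'}$. The exponents of $\Lambda_n$ for the norm
\[
\|x\|'=\max\{T^{-a}|x_0|,\,T^{-\ell}|x_1-\lambda x_0|,\,|x_2|,\dots\}
\]
satisfy $\sum(e-h')_+=\nu(\gamma(h',a)+\ell)$. The exponents smaller than $h'$ are exactly the numbers $h_i(a)$ smaller than $h'$.
\end{lemma}

\begin{proof}
By Mahler's duality theorem~\cite[Chapter~VIII]{cassels}, the exponents are the values of $\lg$ at the minima of $\ZZ[X]\cap\PP_n$ for the norm
\[
\max\{T^a|f_0+\lambda f_1|,\,T^{\ell}|f_1|,\,|f_2|,\dots,|f_n|\}.
\]
Their sum is $\nu(a+\ell)$. Both this norm and $\max\{\|f\|,T^a|f_0|\}$ are $\gtrsim\|f\|$. If $\lg\|f\|<h'$, then $\lg(f_1/f_0)<\nu h'$ by \eqref{eq:der}, so the two norms of $f$ have the same $\lg$. This proves the second claim. The first follows because $\sum h_i(a)=\nu a$.
\end{proof}

Taking $(h',a,\ell,\lambda)=(h,q,r,0)$ we obtain
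\begin{equation}\label{eq:Psi}
\Psi_n=\gamma(h,q)+r,\qquad k\le-\frac{\partial\gamma}{\partial h}(h,q),
\end{equation}
the latter if $h$ is none of the $h_i(q)$. In particular $W_n\ne0$.

\begin{lemma}\label{convex}
We have $\nu(\Psi_d-\Psi_{d+1})\le\vartheta$ for all $d\ge n$. If $r$ is decreased while $h$ and $q$ are kept fixed, then $\vartheta$ does not increase.
\end{lemma}

\begin{proof}
Let $d>n$, and map $(x,y)\in S_d\times S_d$ to $Xx-y\in\Lambda_{d-1}$. The values have norm $\ll H^{-h}$. Two pairs with the same value differ by a pair $(x,y)$ with $Xx=y$ on $\PP_{d-1}$. Such a pair consists of the restriction and the shift of one element of $\Lambda_{d+1}$ of norm $\ll H^{-h}$. Counting values and fibres gives $2\Psi_d\le\Psi_{d-1}+\Psi_{d+1}$, and the first claim follows.

For $0\le r'<r$ apply the same count to the map $(x,y)\mapsto x-y\in\Lambda_n$ on $S_n(r')\times S_{n+1}(r)$. It gives $\Psi_n(r')+\Psi_{n+1}(r)\le\Psi_n(r)+\Psi_{n+1}(r')$.
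\end{proof}

\subsection{The B\'ezoutian}
Fix $d\ge n$. Let $a$ be the least number in $[r,q]$ such that $x_0\lesssim H^{-h}T^a$ on $S_d$, and put
\[
t=q-a,\qquad h'=a-r=h-t.
\]
Call $q'\in[a,q]$ \emph{usable} if $u_0(q')\ge r$. Thus $q$ is usable, and $a$ is usable if and only if $h'\ge h_0(a)$.

For usable $q'$ let $G$ realize the first minimum at the parameter $q'$. After dividing by a power of $X$ we have $G(0)\ne0$. Since $h_0(q')<1$, Gelfond's lemma shows that $G$ and $P$ are coprime. By \eqref{eq:der},
\begin{equation}\label{eq:G}
\|G\|\lesssim H^{h_0(q')},\qquad G_0\lesssim H^{h_0(q')}T^{-q'},\qquad G_1\lesssim H^{h_0(q')}T^{-u_0(q')}.
\end{equation}
For $x\in S_d$ the integer $x(G)=\sum x_iG_i$ is $\lesssim H^{h_0(q')-h}$, so it is zero. Hence $W_d$ annihilates $G$, and $\dim W_d\le n$. Define
\[
B(X,Z)=\frac{P(X)G(Z)-P(Z)G(X)}{X-Z},\qquad F_x(Z)=x\bigl(B(\cdot,Z)\bigr)\in\PP_n.
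\]
For $x\in\Lambda_d$ the polynomial $F_x$ has integer coefficients. The map $x\mapsto F_x$ is injective, because the B\'ezout matrix of two coprime polynomials is invertible.

The Taylor coefficients of $B$ at $(\xi,\xi)$ satisfy
\[
B_{i0}=B_{0i}=P_{i+1}G_0-P_0G_{i+1},\qquad B_{i1}=P_{i+1}G_1-P_1G_{i+1}+B_{i+1,0}.
\]
By \eqref{eq:P} and \eqref{eq:G}, the numbers $b_{il}=H^{-1-h_0(q')}B_{il}$ therefore obey
\begin{equation}\label{eq:B}
b_{il}\lesssim1,\qquad b_{00}\lesssim T^{-q'-\sigma},\qquad b_{i0}=b_{0i}\lesssim T^{-q'},\qquad b_{i1}\lesssim T^{-u_0(q')}.
\end{equation}
Put
\[
E=1+h_0(q')-h,\qquad m=\min\{\sigma+q'-a,\ q'-r\}.
\]
It follows that
\begin{equation}\label{eq:F}
\|F_x\|\lesssim H^E,\qquad F_x(\xi)\lesssim H^ET^{-m}\qquad(x\in S_d).
\end{equation}

An element $x$ of $W_{d+1}$ annihilates both $P$ and $G$, so
\begin{equation}\label{eq:shift}
F_{Xx}=ZF_x.
\end{equation}
Let $J_d$ be the image of $W_d$ under $x\mapsto F_x$. Then $J_d\supseteq J_{d+1}+ZJ_{d+1}$.

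A space $J$ of polynomials of finite dimension $l\ge1$ satisfies $\dim(J+ZJ)\ge l+1$, with equality only if $J=\Delta\PP_{l-1}$ for some polynomial $\Delta$. (In the case of equality, apply induction to $\{F\in J:ZF\in J\}$.) So if $K=\dim W_d\ge1$, then $\dim W_{d+1}\le K-1$. If equality holds here, then
\begin{equation}\label{eq:string}
J_d=\Delta\PP_{K-1},\qquad J_{d+1}=\Delta\PP_{K-2}
\end{equation}
with a primitive $\Delta\in\ZZ[Z]$, where $\PP_{-1}=0$.

\subsection{The key lemma}

\begin{lemma}\label{key}
Suppose that $\dim W_d=K\ge1$ and $\dim W_{d+1}=K-1$. Put $\kappa=K/\nu$ and $j=(d-n)/\nu$. There is $Y\in[0,r]$ such that
\begin{equation}\label{eq:A}
\Psi_d+Y\le\kappa\Bigl(E-\frac{m-Y}{\omega}\Bigr)
\end{equation}
for every usable $q'$, and
\begin{equation}\label{eq:hand}
\Psi_d-Y+\kappa t\le
\begin{cases}\gamma(h',a)-j\Psi_d/\kappa&\text{if }h'\ge r,\\
\gamma(h',a)+r-h'&\text{if }h'<r.\end{cases}
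\end{equation}
\end{lemma}

\begin{proof}
If $a=r$, put $\lambda=0$ and $\ell=r$. Otherwise choose $y\in S_d$ with $|y_0|$ maximal and put $\lambda=y_1/y_0$. Let $\ell$ be the least number in $[0,r]$ such that $x_1-\lambda x_0\lesssim H^{-h}T^{\ell}$ on $S_d$. In both cases $\lambda\lesssim T^{-h'}$. We take
\[
Y=\bigl(\ell-(r-h')_+\bigr)_+ .
\]

Fix a usable $q'$. Use \eqref{eq:string} to write $F_x=\Delta R_x$, and put $b=\lg\|\Delta\|$. For $x\in S_d$ the polynomial $R_x$ has integer coefficients and degree less than $K$. By \eqref{eq:F}, \eqref{eq:low} and Gelfond's lemma,
\begin{equation}\label{eq:R}
\|R_x\|\lesssim H^{E-b},\qquad R_x(\xi)\lesssim H^{E-b}T^{-(m-\omega b)}.
\end{equation}

We claim that also $R_x(\xi)\lesssim H^{E-b}T^{-Y}$. We may assume $Y>0$, so that $a>r$ and $\ell>0$. Let $x^{(i)}\in W_d$ be the element with $R_{x^{(i)}}=Z^i$. By \eqref{eq:shift} and \eqref{eq:string}, the functionals $x^{(i)}$ and $x^{(i+1)}$ are the restriction and the shift of one element of $W_{d+1}$. Hence $x^{(i+1)}(f)=x^{(i)}(Xf)$ on $\PP_{d-1}$. As $K\le d$, bilinearity gives
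\[
x(R_yf)=y(R_xf)\qquad(x\in W_d,\ f\in\PP_1).
\]
For $x\in S_d+S_d$, the choices $f=X-\xi$ and $f=1$ yield
\[
x_1R_y(\xi)-y_1R_x(\xi)\lesssim H^{E-b-h},\qquad
x_0R_y(\xi)-y_0R_x(\xi)\lesssim H^{E-b-h}T^r.
\]
We eliminate $R_y(\xi)$ and divide by $y_0$. Since $2r-a=r-h'$, we get
\[
(x_1-\lambda x_0)\,R_x(\xi)\lesssim H^{E-b-h}T^{(r-h')_+}.
\]
Both factors on the left are linear in $x$. By testing a maximizer of each factor on $S_d$, and the sum of these two points, we see that the product of the two maxima obeys the same bound. The claim follows from the definition of $\ell$.

A finite subset of $\ZZ^K$ that spans $\mathbb{R}^K$ has at most $3^KD$ elements, where $D$ is the largest determinant of $K$ of them. Indeed, all its points have coordinates in $[-1,1]$ in a basis that attains $D$. Apply this to the $R_x$, and compute determinants from Taylor coefficients at $\xi$. We obtain
\begin{equation}\label{eq:vol}
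\Psi_d\le\kappa(E-b)-\max\{Y,\ m-\omega b\}.
\end{equation}
Since $\kappa\le\omega$, the right hand side is largest for $b=(m-Y)/\omega$. This proves \eqref{eq:A}.

Now equip $\Lambda_d\cap W_d$ with the norm $\|\cdot\|'$ of Lemma~\ref{transfer}. On $S_d$ this norm is $\lesssim H^{-h}$. So the $K$ exponents are at least $h$ and satisfy $\sum(e-h)\ge\nu\Psi_d$. The largest of them, say $e^{\ast}$, is at least $h+\Psi_d/\kappa$. Restriction to $\PP_n$ is injective and does not increase the norm. Hence Lemma~\ref{transfer} gives
\begin{equation}\label{eq:pre}
\gamma(h',a)+\ell\ge\Psi_d+\kappa t,
\end{equation}
which implies \eqref{eq:hand} for $h'<r$.

Let $h'\ge r$, so that $Y=\ell$. Then $\|Xx\|'\lesssim\|x\|'$, because $x_1\lesssim T^r\|x\|'$ and
\[
(Xx)_1-\lambda(Xx)_0=\xi(x_1-\lambda x_0)+x_2-\lambda x_1 .
\]
Let $V\ne0$ be a subspace of $W_d$. By \eqref{eq:shift}, the functionals $X^ix$ with $x\in V$ and $0\le i\le d-n$ span a space of dimension at least $\dim V+d-n$ on $\PP_n$. So for each $h''<e^{\ast}$, the lattice $\Lambda_n$ has at least $d-n$ more exponents above $h''$ than $\Lambda_d\cap W_d$. Integration over $h''\ge h'$ allows us to add $j(e^{\ast}-h')\ge j\Psi_d/\kappa$ to the right hand side of \eqref{eq:pre}.
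\end{proof}

We also need to control $\vartheta$.

\begin{lemma}\label{theta}
The number $\bar b=1-u-\vartheta$ is non-negative. If $\dim W_n-\dim W_{n+1}=1$, then
\begin{equation}\label{eq:theta}
k\vartheta\ge\Psi_n+\max\bigl\{\min\{\sigma,h\}-\omega\bar b,\ \ r+2u-2\omega\bar b\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $d=n$ and $q'=q$, so that $E=1-u$. Let $\Delta$ be any primitive common divisor of $J_n$, and put $b=\lg\|\Delta\|$ and $R_x=F_x/\Delta$. We first show that $b\le\bar b$. The choice $\Delta=1$ then gives $\bar b\ge0$.

For an integer $N$ put $g(N)=\gcd(P(N),G(N))$. This number divides $\operatorname{Res}(P,G)$. Fix a large integer $M$ and let $V=\prod_{1\le i<l\le M}(l-i)$. Since $P$ is primitive, for each prime $p$ at most $n+1$ of the values $P(1),\dots,P(M)$ have larger $p$-adic order than $V$. Hence $g(1)\cdots g(M)$ divides $V^M\operatorname{Res}(P,G)^{n+1}$. Also, all but at most $n+1$ of these values have $\lg$ equal to $1$. As $M$ is arbitrary, there are fixed integers $N$ with $\lg P(N)=1$ and $\lg g(N)$ as small as we like. Write $g=g(N)$.

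On $S_n$ the integer $R_x(N)$ takes $\lesssim H^{E-b}$ values. Thus $\gtrsim H^{\nu\Psi_n-E+b}$ elements $x$ of $S_n-S_n$ satisfy $F_x(N)=0$. For each of them define a functional $\tilde x$ on $\PP_{n+1}$ by
\[
\tilde x(P)=0,\qquad \tilde x\bigl((X-N)f\bigr)=g\,x(f)\quad(f\in\PP_n).
\]
From $F_x(N)=0$ we get $\tilde x(G)=0$. Some integer combination of $P$ and $G$ is congruent to $g$ modulo $X-N$. Hence $\tilde x(1)\in\ZZ$, and so $\tilde x\in\Lambda_{n+1}$.

Our norm is dual, up to constants, to $\max\{\|f\|,T^q|f_0|,T^r|f_1|\}$. By \eqref{eq:P}, the polynomial $P/P(N)$ has size $\lesssim1$ in the latter norm. Writing $f\in\PP_{n+1}$ as $f(N)P/P(N)+(X-N)\tilde f$, we find $\|\tilde x\|\lesssim gH^{-h}$. Therefore
\[
\nu\Psi_{n+1}+(n+1)\lg g\ge\nu\Psi_n-E+b,
\]
and $b\le\bar b$ follows.

Now let $K=\dim W_n=\dim W_{n+1}+1$, and take $\Delta$ from \eqref{eq:string}. By \eqref{eq:vol},
\[
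\Psi_n\le k(E-b)-\min\{\sigma,h\}+\omega b .
\]
As $k\le\omega$, we may replace $b$ by $\bar b$. This gives the first bound in \eqref{eq:theta}.

If $K=1$, then $k\vartheta=\Psi_n$. The first bound shows that $\omega\bar b\ge r+u$, so the second bound holds as well. Let $K\ge2$. For $x\in S_n$, the estimates \eqref{eq:B} give
\[
F_x(\xi)-x_0B_{00}\lesssim H^ET^{-h},\qquad F_x'(\xi)-x_0B_{01}\lesssim H^ET^{-u},
\]
while $x_0B_{00}\lesssim H^ET^{-\sigma}$ and $x_0B_{01}\lesssim H^E$. By \eqref{eq:basic}, all $x,y\in S_n$ therefore satisfy
\[
\Delta(\xi)^2(R_xR_y'-R_x'R_y)(\xi)=(F_xF_y'-F_x'F_y)(\xi)\lesssim H^{2E}T^{-r-2u}.
\]
The determinant count used for \eqref{eq:vol} now yields $\Psi_n\le k(E-b)-(r+2u)+2\omega b$. Again we may replace $b$ by $\bar b$.
\end{proof}

\section{Proof of Theorem~\ref{count}}

\subsection{The comparison function}
For $0\le r\le u_0<1$ put
\[
\beta=\begin{cases}\min\Bigl\{\dfrac{15r^2}{4\eta_0},\dfrac{13}{30}\Bigr\},&r\le\frac13,\\[2mm]0,&r>\frac13,\end{cases}
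\qquad p_1=\tfrac47(\eps+\beta),\qquad
p_2=\begin{cases}\eps,&r\le\frac17,\\ \frac74r,&r>\frac17.\end{cases}
\]

\begin{lemma}\label{num}
The following statements hold for $0\le r\le u_0$.
\begin{enumerate}
\item[(i)] $\phi\ge r-\eps$, $\phi\ge-r/42$ and $\phi+\chi\eta\ge0$.
\item[(ii)] $\phi'\le\min\{1,3u_0\}$. If $r\le\frac13$, then also $\phi'\le\min\{\frac56,\frac{16}{15}\eta^2\}$.
\item[(iii)] If $\tilde\phi$ belongs to a value $\tilde u_0\ge r$, then $\tilde\phi(r)\le\phi(r)+\beta(\tilde u_0-u_0)_+$.
\item[(iv)] Let $i\in\{1,2\}$. If $r<\eta_0/7$, then $42p_i\le(\sqrt i+\sqrt2)^2$. Otherwise $0<\phi<r$ and
\[
\sqrt{p_i\eta}\le\sqrt{r-\phi}+\sqrt{(i-\tfrac12)\phi}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le\frac13$ put $s=r/\eta_0\le\frac34$ and $L=1+\frac53s=\eta/\eta_0$. Then $\phi=\eta_0\Phi(s)$, where
\[
\Phi(s)=3L-2s-C(s)L^{3/5},\qquad C(s)=3+\tfrac1{28}\bigl(\min\{L,\tfrac{26}{21}\}^{2/5}-1\bigr).
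\]
For $s\ge\frac17$ we have $C(s)=C=3.003185\ldots$. The derivative $\Phi'=3-C(s)L^{-2/5}-\chi$ is increasing, $\Phi'(0)=-\frac1{42}$, and $\Phi''\le2$ for $s\ne\frac17$. We record
\[
\Phi(\tfrac17)=0.01479\ldots,\qquad \Phi'(\tfrac17+)=0.24272\ldots,
\]
\[
\Phi(\tfrac34)=0.36469\ldots,\qquad \Phi'(\tfrac34)=0.82875\ldots.
\]

(i) As $\phi'\le1$, it suffices to check the first claim at $r=u_0$. If $u_0\le\frac13$, then
\[
u_0-\phi(u_0)\le C\eta_0^{2/5}-\tfrac95\eta_0-\tfrac65\le\tfrac{27}{10}\bigl(\tfrac{2C}9\bigr)^{5/3}-\tfrac65=0.17608\ldots<\eps=0.17647\ldots.
\]
If $u_0>\frac13$, then $\eta_0=\frac49$. For $r\ge\frac13$ we have $2+\phi'=(2+\Phi'(\frac34))e^{r-1/3}$ until $\phi'=2r+\phi$ reaches $1$, and $\phi'=1$ afterwards. Hence for $r\ge\frac13$,
\begin{equation}\label{eq:tail}
0.17<r-\phi\le3\log\frac{3}{2+\Phi'(\frac34)}=0.17632\ldots<\eps .
\end{equation}
The other two claims follow from the convexity of $\phi$ and from $\Phi(\frac17)>0$.

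(ii) For $r\le\frac13$ put $\tau=L^{-2/5}\ge(4/9)^{2/5}=0.7229\ldots$. Then
\[
\phi'\le3(1-\tau)<\tfrac56,\qquad \phi'/\eta^2\le\tfrac{243}{16}(1-\tau)\tau^5\le\tfrac{243}{16}\cdot5^5/6^6<\tfrac{16}{15}.
\]
If $u_0\le\frac13$, then $\tau\ge\eta_0^{2/5}\ge1-u_0$ by concavity, so $\phi'\le3u_0$. For larger $u_0$ this is trivial.

(iii) For $r>\frac13$ the two functions agree. For $r\le\frac13$ we have $-\partial\phi/\partial\eta_0=\psi(s)$, where $\psi=s\Phi'-\Phi$ is non-negative and increasing. The recorded values give $\psi(\frac34)<0.26$ and $\psi(\frac17+)<\frac1{49}$. Together with $\psi'\le2s$ this shows $\psi\le\min\{s^2,0.26\}$. Now integrate, using $\tilde\eta_0\ge\frac49$ and $\eta_0-\tilde\eta_0\le\frac53(\tilde u_0-u_0)_+$.

(iv) Let $r\le\frac13$. Then $r\le r/\eta=s/L$, so $\beta\le15s^2/(4L)$. If $s<\frac17$, then $p_1<0.137$ and $p_2=\eps$, and the claim follows.

If $s\ge\frac17$, then $\frac1{10}\le\phi/r\le\frac12$ by convexity. The square of $\sqrt{r-\phi}+\sqrt{(i-\frac12)\phi}$ is then at least $1.37r$ for $i=1$ and at least $1.78r$ for $i=2$. As $s/L\ge\frac3{26}$, we have $p_2\le\frac74s/L$. It remains to see that $p_1\le1.37s/L$. For $s\ge0.45$ this follows from $p_1<0.35$. For $\frac17\le s\le0.45$ it follows from
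\[
\tfrac47\eps L\le s\bigl(1.37-\tfrac{15}7s\bigr),
\]
which holds at both endpoints and hence between them.

Finally let $r>\frac13$. Then $\eta=1$, and \eqref{eq:tail} gives $p_1<r-\phi$ and $\frac1{10}\le\phi/r\le\frac56$. In this range the lower bound $1.78r$ for $i=2$ is still valid.
\end{proof}

\subsection{A pointwise inequality}
For $r\ge0$ let $\Xi(r)$ be the least non-negative number such that
\begin{equation}\label{eq:Xi}
\gamma(a-r',a)\le\phi_a(r')+\eps(1-h_0(a))+\Xi(r)
\end{equation}
for all admissible $a$ and all $r'\in[r,u_0(a)]$. The function $\Xi$ is bounded and non-increasing. We have to show that it vanishes.

We return to the setting of Section~3. The functions $\gamma$, $\phi$, $\eta$, $\chi$ are evaluated at $(h,q)$ and at $r=q-h$, respectively. Put
\[
z=(\vartheta-\eta)_+,\qquad \bar u=\tfrac35(1-\eta),\qquad \Pi=\eps(1-h_0)+\Xi(r).
\]
Then $0\le\bar u\le u$, and $r+\bar u\le\frac13$ if $\bar u>0$. Also $\phi+\Pi\ge\gamma\ge0$.

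\begin{lemma}\label{point}
If $k\le\phi'$, then $k(\eta+z)\ge2r+2\gamma-\phi-2\Pi-\chi\eta$.
\end{lemma}

\begin{proof}
Let $d\ge n$ be minimal with $\dim W_d-\dim W_{d+1}\le1$. Put $\kappa=\nu^{-1}\dim W_d$ and $j=(d-n)/\nu$. Then $k\ge\kappa+2j$. By \eqref{eq:Psi} and Lemma~\ref{convex},
\begin{equation}\label{eq:chain}
\gamma+r\le\Psi_d+j(\eta+z).
\end{equation}
Thus $2r+2\gamma-k(\eta+z)\le D$, where $D=2\Psi_d-\kappa(\eta+z)$. Suppose that the lemma fails. Then
\begin{equation}\label{eq:contra}
D>\phi+\chi\eta+2\Pi\ge2\Pi .
\end{equation}
In particular $\kappa>0$, so Lemma~\ref{key} applies. By Lemma~\ref{num}(ii) we have $\kappa\le\min\{1,3h_0\}$. Define $\zeta$ by $\Psi_d+Y=\kappa(\eta-\zeta)$. Then
\begin{equation}\label{eq:D}
D+\kappa z=\kappa(\eta-2\zeta)-2Y=\Psi_d-Y-\kappa\zeta ,
\end{equation}
so $\zeta<\frac12$. For every usable $q'$, inequality \eqref{eq:A} gives
\begin{equation}\label{eq:zeta}
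\zeta\ge h_0-h_0(q')+\frac{m-Y}{\omega}-\frac23\bar u .
\end{equation}

There are two possibilities for $\gamma(h',a)$. If $h'<h_0(a)$, then by \eqref{eq:base}
\begin{equation}\label{eq:old1}
\gamma(h',a)=r-\eps h'\le r-\eps+\Pi+\eps t .
\end{equation}
If $h'\ge h_0(a)$, then $a$ is usable. Put $\delta=h_0-h_0(a)\ge0$, so that $u_0(a)=u_0+\delta-t$. By \eqref{eq:Xi} and Lemma~\ref{num}(iii),
\begin{equation}\label{eq:old2}
\gamma(h',a)\le\phi+\Pi+\eps\delta+\beta(\delta-t)_+ .
\end{equation}

\smallskip
\emph{Case 1: $h'<\sigma$.} For $q'=q$ we have $m=h$. Hence \eqref{eq:zeta}, \eqref{eq:basic} and \eqref{eq:D} give
\begin{equation}\label{eq:case1}
\zeta\ge\tfrac12(h-Y)-\tfrac23\bar u\ge0,\qquad D\le\kappa(1-h_0)-Y .
\end{equation}
In view of \eqref{eq:contra} this forces $\kappa>2\eps$.

Assume first that $h'\ge r$. Then $D\le\gamma(h',a)-\kappa(\zeta+t)$ by \eqref{eq:hand} and \eqref{eq:D}. If $h'<h_0(a)$, then \eqref{eq:old1} gives $D\le\phi+\Pi$. If $h'\ge h_0(a)$, take $q'=a$. Then $m=h'$, and
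\[
h'-r=h_0(a)+u_0(a)-2r\ge2(u_0(a)-r)=2(u+\delta-t).
\]
So $\zeta+t\ge2\delta$ by \eqref{eq:zeta}. As $\eps+\beta<4\eps$, estimate \eqref{eq:old2} again gives $D\le\phi+\Pi$. Both conclusions contradict \eqref{eq:contra}.

Assume now that $h'<r$. Then $h_0(a)\ge a/2>h'$. By \eqref{eq:hand} and \eqref{eq:old1} we have $\Psi_d-Y\le2r-\kappa h$. With \eqref{eq:D} and \eqref{eq:case1} this yields
\[
D\le2r-\tfrac32\kappa h_0+\tfrac12\kappa Y .
\]
Multiply this by $1-h_0$, and add $\frac32h_0$ times the second inequality of \eqref{eq:case1}. Since $\kappa\le3h_0$, we get $D\le4r(1-h_0)/(2+h_0)$. As $r\le h_0$, it follows that
\[
0<D-2\Pi\le(1-h_0)\Bigl(\frac{4r}{2+h_0}-2\eps\Bigr)\le(1-r)\Bigl(\frac{4r}{2+r}-2\eps\Bigr)\le r-\eps .
\]
The last step is equivalent to $79r^2-43r+6\ge0$, which holds for all $r$. Since $r-\eps\le\phi$, we have contradicted \eqref{eq:contra}.

\smallskip
\emph{Case 2: $h'\ge\sigma$.} Here $h'\ge r$. From $D>0$ and \eqref{eq:chain} we get
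\[
j\Psi_d/\kappa\ge\tfrac12j(\eta+z)\ge\tfrac12(r-\Psi_d)_+ .
\]
So \eqref{eq:hand} and \eqref{eq:D} imply
\begin{equation}\label{eq:case2}
D+\tfrac14(2r-D-\kappa\eta)_+\le\gamma(h',a)-\kappa(\zeta+t).
\end{equation}
We claim that $\zeta\ge0$ and that, for some $i\in\{1,2\}$,
\begin{equation}\label{eq:claim}
\gamma(h',a)-\kappa(\zeta+t)\le\phi+\Pi+(p_i-i\kappa)\zeta .
\end{equation}
Put $\mu=1+r+\bar u$. Then $\mu\le1+u_0\le\omega$ and $\frac34\le(1+r)/\mu\le1-\frac34\bar u$.

Let $h'\ge h_0(a)$ and take $q'=a$, so that $m=\sigma$. By \eqref{eq:base} we have $u_0+\delta-t\le\sigma(1-\delta)$. Hence $\mu\le\omega(1-(\delta-t)_+)$, and \eqref{eq:zeta} gives
\[
\zeta\ge\delta+1-\frac{1+r}{\omega}-\frac23\bar u\ge\delta+\frac34(\delta-t)_+=\min\{\delta,t\}+\frac74(\delta-t)_+ .
\]
Therefore
\[
\eps\delta+\beta(\delta-t)_+-\kappa t\le(\eps-\kappa)\min\{\delta,t\}+(\eps+\beta)(\delta-t)_+\le\max\{p_1,p_2-\kappa\}\,\zeta .
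\]
Now \eqref{eq:claim} follows from \eqref{eq:old2}.

Let $h'<h_0(a)$ and take $q'=q$, so that $m=\sigma+t$. Then $\zeta\ge1-(1+r-t)/\omega-\frac23\bar u$. Since $\zeta<\frac12$, the number $1+r-t$ is positive. We may thus replace $\omega$ by $\mu$, and we obtain $t\le\mu\zeta$. If $\kappa\ge\eps$, then \eqref{eq:old1} gives \eqref{eq:claim} with $i=1$. Otherwise it gives
\[
\gamma(h',a)-\kappa(\zeta+t)\le r-\eps+\Pi+(\eps\mu-2\kappa)\zeta .
\]
For $r>\frac17$ we have $\eps\mu\le p_2$. For $r\le\frac17$ we have
\[
r-\eps+\eps(\mu-1)\zeta\le r-\tfrac56\eps\le-r/42\le\phi.
\]
In both cases \eqref{eq:claim} holds with $i=2$. The claim is proved.

Write $p=p_i$. By \eqref{eq:contra}, \eqref{eq:case2} and \eqref{eq:claim}, the number $D_1=D-\phi-\Pi$ satisfies
\[
\chi\eta<D_1\le(p-i\kappa)\zeta .
\]
In particular $p>i\kappa$. Moreover $D_1\le D\le\kappa(\eta-2\zeta)$.

If $r<\eta_0/7$, the Cauchy--Schwarz inequality and Lemma~\ref{num}(iv) give
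\[
\eta\ge D_1\Bigl(\frac1\kappa+\frac2{p-i\kappa}\Bigr)\ge D_1\frac{(\sqrt i+\sqrt2)^2}{p}\ge42D_1>\eta,
\]
which is absurd.

If $r\ge\eta_0/7$, we use $D>\phi+2\Pi$ in \eqref{eq:case2} and in $D\le\kappa(\eta-2\zeta)$. Together with \eqref{eq:claim} this gives
\[
2r-\phi-\kappa\eta<4(p-i\kappa)\zeta\le2(p-i\kappa)(\eta-\phi/\kappa).
\]
By the inequality of arithmetic and geometric means,
\[
r-\phi<p\eta+(i-\tfrac12)\phi-(i-\tfrac12)\kappa\eta-\frac{p\phi}{\kappa}\le\Bigl(\sqrt{p\eta}-\sqrt{(i-\tfrac12)\phi}\Bigr)^2 .
\]
Since $p\eta>i\kappa\eta\ge i\phi$, this contradicts Lemma~\ref{num}(iv).
\end{proof}

\subsection{Integration}
Lemma~\ref{point} involves $\eta+z$, while \eqref{eq:phi} involves $\eta$. We compensate for this by a term quadratic in $z$. This works because $z$ can increase only where \eqref{eq:theta} applies, and there we have a surplus proportional to $z$.

\begin{proof}[Proof of Theorem~\ref{count}]
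Fix an admissible $q$. Let $h$ run through $[h_0,q]$, with $r=q-h$. Then $\vartheta$ is a Lipschitz function of $h$. By the second part of Lemma~\ref{convex}, almost everywhere
\begin{equation}\label{eq:slope}
\frac{d\vartheta}{dh}\le-(\dim W_n-\dim W_{n+1})\le-1 .
\end{equation}
Lemma~\ref{theta} gives $z\le\frac23\bar u$. So $z=0$ at $h=h_0$. Wherever $z>0$ we have $r<\frac13$ and $d\eta/dh=-\frac53$. Put $c=\frac85$ and
\[
\Theta=\gamma-\phi-\eps(1-h_0)+c\eta z^2,\qquad \bar k=\phi'+\frac{d}{dh}(c\eta z^2).
\]
By \eqref{eq:base} and Lemma~\ref{num}(i) we have $\Theta(h_0)\le0$. By \eqref{eq:Psi} we have $d\Theta/dh\le\bar k-k$ almost everywhere. We show that
\begin{equation}\label{eq:goal}
\bar k-k\le\tfrac92\,\Xi(r)\qquad\text{for almost all $h$ with }\Theta(h)>0.
\end{equation}

Suppose first that $z=0$ or that $\dim W_n-\dim W_{n+1}\ge2$. By \eqref{eq:slope},
\[
\bar k\le\phi'-\tfrac23c\eta z-\tfrac53cz^2\le\phi' .
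\]
So we may assume $k\le\phi'$. If $z>0$, then $\phi'\le\frac23c\eta^2$ by Lemma~\ref{num}(ii). Hence in any case
\[
(\eta+z)\bar k\le\eta\phi'-2c\eta z^2 .
\]
On the other hand, Lemma~\ref{point}, the inequality $\Theta>0$ and \eqref{eq:phi} give
\[
(\eta+z)k\ge2r+\phi-\chi\eta-2c\eta z^2-2\Xi(r)\ge\eta\phi'-2c\eta z^2-2\Xi(r).
\]
As $\eta\ge\frac49$, we obtain \eqref{eq:goal}.

Suppose now that $z>0$ and $\dim W_n-\dim W_{n+1}=1$. Then $\eta+z=\vartheta\le1-\bar u$ and $0\le\bar b\le\frac23\bar u-z$. Put
\[
A=\tfrac56+\tfrac43c(1-\bar u)^2<3.
\]
The maximum in \eqref{eq:theta} is at least $r+Az$. We check this in three cases.
\begin{itemize}
\item If $\sigma\le\frac12$, its second term is at least $r+2u-3\bar b\ge r+3z$.
\item If $h\le\sigma$, its first term is at least $r+2u-2\bar b\ge r+3z$.
\item Otherwise its first term is $\sigma-\omega\bar b\ge\frac12-\frac32\bar b\ge r+\frac16+\frac32z$. This suffices, because $(A-\frac32)z\le\frac{22}{15}(1-\bar u)^2\cdot\frac23\bar u<\frac16$.
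\end{itemize}
By \eqref{eq:theta}, \eqref{eq:Psi} and $\Theta>0$ we conclude that
\[
(\eta+z)k\ge\gamma+2r+Az\ge\eta\phi'-c\eta z^2+Az .
\]
By \eqref{eq:slope} we have $\bar k\le\phi'+\frac43c\eta z-\frac53cz^2$. Since $\phi'\le\frac56$, it follows that
\[
(\eta+z)\bar k\le\eta\phi'-c\eta z^2+z\bigl(\phi'+\tfrac43c(\eta+z)^2\bigr)\le\eta\phi'-c\eta z^2+Az .
\]
Thus $\bar k\le k$, and \eqref{eq:goal} is proved.

Integration of \eqref{eq:goal} gives $\Theta(h)\le\frac92\int_r^1\Xi$. This holds for every admissible $q$, so
\[
\Xi(r)\le\frac92\int_r^1\Xi(s)\,ds\qquad(0\le r\le1).
\]
By Gronwall's inequality $\Xi$ vanishes identically.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Suppose that $w_n^{\ast}(\xi)<(17n-3)/20$. This is assumption \eqref{eq:hyp}, so Theorem~\ref{count} applies.

The function $h_0$ is continuous, $h_0(0)=0$, and $h_0(\omega)\ge1$ by \eqref{eq:base}. Hence there are admissible $q$ for which $h_0(q)$ is arbitrarily close to $1$. For these $q$ we have $u_0(q)\ge\eps h_0(q)>1/84$, so we may take $r=\eta_0/84$.

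In the notation of the proof of Lemma~\ref{num}, we have $\Phi(s)\le s^2-s/42$ for $s<\frac17$. Therefore $\phi_q(r)\le-\frac49\cdot84^{-2}$, and Theorem~\ref{count} gives
\[
0\le\gamma(q-r,q)\le-\tfrac49\cdot84^{-2}+\eps\bigl(1-h_0(q)\bigr).
\]
This is false when $h_0(q)$ is close enough to $1$. The theorem follows. \qed

\begin{thebibliography}{99}

\bibitem{bs} D.~Badziahin and J.~Schleischitz, \emph{An improved bound in Wirsing's problem}, Trans. Amer. Math. Soc. 374 (2021), 1847--1861.

\bibitem{bug03} Y.~Bugeaud, \emph{Mahler's classification of numbers compared with Koksma's}, Acta Arith. 110 (2003), 89--105.

\bibitem{bugbuch} Y.~Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge Tracts in Mathematics 160, Cambridge University Press, 2004.

\bibitem{cassels} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{ds67} H.~Davenport and W.~M.~Schmidt, \emph{Approximation to real numbers by quadratic irrationals}, Acta Arith. 13 (1967), 169--176.

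\bibitem{ds69} H.~Davenport and W.~M.~Schmidt, \emph{Approximation to real numbers by algebraic integers}, Acta Arith. 15 (1969), 393--416.

\bibitem{dixit} A.~B.~Dixit, \emph{On the $p$-adic Wirsing problem}, arXiv:2608.17686.

\bibitem{hr} G.~Heinig and K.~Rost, \emph{Algebraic methods for Toeplitz-like matrices and operators}, Birkh\"auser, 1984.

\bibitem{laurent} M.~Laurent, \emph{Simultaneous rational approximation to the successive powers of a real number}, Indag. Math. 14 (2003), 45--53.

\bibitem{poels} A.~Po\"els, \emph{On approximation to a real number by algebraic numbers of bounded degree}, Ann. of Math. 201 (2025), 307--330.

\bibitem{pr} A.~Po\"els and D.~Roy, \emph{Simultaneous rational approximation to successive powers of a real number}, Trans. Amer. Math. Soc. 375 (2022), 6385--6415.

\bibitem{tsi} K.~I.~Tsishchanka, \emph{On approximation of real numbers by algebraic numbers of bounded degree}, J. Number Theory 123 (2007), 290--314.

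\bibitem{wirsing} E.~Wirsing, \emph{Approximation mit algebraischen Zahlen beschr\"ankten Grades}, J. Reine Angew. Math. 206 (1961), 67--77.

\end{thebibliography}

\end{document}
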